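\documentclass{amsart}

\usepackage{amssymb, amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\R}{\mathbb R}
\newcommand{\cD}{\mathcal D}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cU}{\mathcal U}
\newcommand{\one}{\mathbf 1}
\newcommand{\hF}{\hat F}
\newcommand{\hP}{\hat P}
\newcommand{\tP}{\widetilde P}
\newcommand{\tM}{\widetilde M}
\newcommand{\Fin}{F_{\rm in}}
\newcommand{\la}[1]{\langle #1 \rangle}
\DeclareMathOperator{\sgn}{sgn}
\def\O{\Omega}
\def\e{\epsilon}
\def\p{\partial}
\def\vp{\varphi}

\numberwithin{equation}{section}
\allowdisplaybreaks

\begin{document}

\title[Uniqueness and global stability with incoming data]
{Unconditional uniqueness and global stability of stationary solutions to the Boltzmann equation with the incoming boundary condition}
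\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We study the Boltzmann equation for hard spheres and cutoff hard potentials in a bounded convex domain of $\R^3$ with prescribed incoming data. Either the data are close to a Maxwellian, or they are arbitrary between two Gaussians and the domain is small. We prove that the stationary problem has exactly one weak solution, with no restriction on the size of the solution. In particular, the $H^s_x$ regularity known for the perturbative solution holds for every weak solution. We also prove that this nonequilibrium state attracts, strongly in $L^1$, the DiPerna--Lions solutions issued from all initial data of finite mass, energy and entropy. The proof uses a Lyapunov functional made of a shifted entropy and a nonlinear virial term. Cold and dense regions, which the virial term does not control, are treated by a scale invariant inequality between the entropy production and the Hellinger distance to the Maxwellians.
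\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction} \label{sec:intro}

This article concerns the stationary problem
\begin{equation} \label{BVP}
\begin{cases}
v \cdot \nabla_x F = Q(F, F) &\mbox{ in } \O \times \R^3,\\
F = F_0 &\mbox{ on } \Gamma^-,
\end{cases}
\end{equation}
and the corresponding evolution problem
\begin{equation} \label{IBVP}
\begin{cases}
\p_t F + v \cdot \nabla_x F = Q(F, F) &\mbox{ in } (0, \infty) \times \O \times \R^3,\\
F = F_0 &\mbox{ on } (0, \infty) \times \Gamma^-,\\
F = \Fin &\mbox{ at } t = 0.
\end{cases}
\end{equation}
The domain $\O \subset \R^3$ is bounded, convex and of class $C^1$. It contains the origin, its diameter is $d$, and its outward normal is $n$. The sets $\Gamma^\pm := \{ (x, v) \in \p\O \times \R^3 \mid \pm n(x) \cdot v > 0 \}$ carry the measure $d\xi := |n \cdot v|\,d\sigma_x dv$. The collision operator is $Q(F, F) = Q^+(F, F) - F \nu_F$ with
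\[
Q^+(F, F) := \iint F' F_*' B\,d\omega dv_*, \qquad \nu_F := \iint F_* B\,d\omega dv_*.
\]
Here $\omega$ ranges over the unit vectors with $\cos\theta := \omega \cdot (v_* - v)/|v_* - v| > 0$, and $F_*$, $F'$, $F_*'$ are the values of $F$ at $v_*$ and at
\[
v' := v + ((v_* - v) \cdot \omega)\omega, \qquad v_*' := v_* - ((v_* - v) \cdot \omega)\omega.
\]
We assume throughout that
\begin{equation} \label{B}
B = |v - v_*|^\gamma b(\cos\theta), \qquad 0 \leq \gamma \leq 1, \qquad 0 < b(\cos\theta) \leq C \cos\theta.
\end{equation}
This includes hard spheres. We write $d\Xi := B\,d\omega dv_* dv$, $M(v) := \pi^{-3/2} e^{-|v|^2}$ and $\la{v} := (1 + |v|^2)^{1/2}$.

Stationary solutions near $M$ go back to Guiraud \cite{Gui}, and the regime of large Knudsen numbers is discussed by Maslova \cite{Mas}. Their regularity has been studied by H.~Chen and Kim \cite{CK} for diffuse reflection, and by I.~Chen, Chuang, Hsia, Kawagoe and Su \cite{CCHS, CHK, CHKS} for incoming data. Kawagoe \cite{Kaw} constructed a solution of \eqref{BVP} with $H^{1-}_x$ regularity in every bounded convex $C^1$ domain. In the nonlinear case, these results describe one solution, which is unique in a small ball. Stability results are local as well. Esposito, Guo, Kim and Marra \cite{EGKM} proved stability under small perturbations for non-isothermal diffuse walls. Duan, Huang, Wang and Zhang \cite{DHWZ} allowed bounded perturbations that are small in $L^p$, and Medina \cite{Med} recently treated Maxwell walls.

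Much less is known about large solutions. Arkeryd and Nouri \cite{AN02} constructed weak stationary solutions for a truncated collision operator, without uniqueness. Global solutions of \eqref{IBVP} come from the theory of DiPerna and Lions \cite{DL89, DL91, Cer, Ham, JZ}. Their regularity is unknown, and examples of nonuniqueness on the torus have been announced \cite{OAI}. When the boundary is in equilibrium, the $H$ theorem forces them to approach Maxwellians \cite{Des, Lio, AN97}. Otherwise the stationary state produces entropy at a positive rate, so that the $H$ theorem gives only bounds which grow with time. The weak-strong uniqueness theorem of Lions \cite{Lio} rests on Gronwall's lemma, and applies neither to \eqref{BVP} nor to the limit $t \to \infty$. Thus two questions remain behind the regularity theory. Is the regular solution the only stationary state? Does a gas which starts far from it converge to it? We answer both affirmatively.

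We need the following notation. Let $H(a\,|\,c) := a \log(a/c) - a + c$ and
\begin{gather*}
D(F) := \frac14 \int (FF_* - F'F_*') \log \frac{FF_*}{F'F_*'}\,d\Xi,\\
E(F) := \int_\O \int_{\R^3} F (\la{v}^2 + |\log F|)\,dvdx.
\end{gather*}
A function $F$ is a \emph{mild solution} of \eqref{BVP} or \eqref{IBVP} if, on almost every characteristic segment, $Q^+(F, F)$ and $F\nu_F$ are integrable, and $F$ is absolutely continuous, has derivative $Q(F, F)$ and starts from the prescribed value. This also defines the trace of $F$ on $\Gamma^+$. For the local Maxwellians
\begin{equation} \label{cM}
\cM(x, v) = a_0 e^{\lambda x \cdot v - a_2 |v|^2}, \qquad a_0, a_2 > 0, \quad \lambda \geq 0,
\end{equation}
we put
\begin{align*}
\cR_\cM(F) := {}& \int_\O D(F)\,dx + \int_{\Gamma^+} H(F\,|\,\cM)\,d\xi - \int_{\Gamma^-} H(F_0\,|\,\cM)\,d\xi\\
&+ \lambda \int_\O \int_{\R^3} |v|^2 (F - \cM)\,dvdx.
\end{align*}
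A \emph{weak solution of \eqref{IBVP}} is a nonnegative mild solution such that $E(F(t))$ is bounded on bounded time intervals and
\begin{equation} \label{entropy}
\iint H(F(t)\,|\,\cM)\,dvdx + \int_0^t \cR_\cM(F(t'))\,dt' \leq \iint H(\Fin\,|\,\cM)\,dvdx
\end{equation}
for all $t > 0$ and all $\cM$ in \eqref{cM}. A \emph{weak solution of \eqref{BVP}} is a nonnegative mild solution with $\la{v}^2 F \in L^1(\O \times \R^3)$ and $\cR_\cM(F) \leq 0$ for all such $\cM$. For classical solutions these inequalities are identities. We explain in the appendix why the solutions produced by the DiPerna--Lions scheme satisfy \eqref{entropy}. We also show there that the stationary inequality is automatic under an integrability condition, for instance if $\la{v}^7 F$ is bounded.

Our main result is the following.

\begin{theorem} \label{main}
Assume \eqref{B}, and let $F_0 \geq 0$ be a measurable function satisfying one of the following conditions.
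\begin{enumerate}
\item[(I)] $|F_0 - M| \leq \delta_0 M^{1 - \delta_0}$, where $\delta_0 = \delta_0(\O, B) > 0$ is sufficiently small.
\item[(II)] $A_0^{-1} e^{-A_0 |v|^2} \leq F_0 \leq A_0 e^{-|v|^2/A_0}$ with an arbitrary $A_0 \geq 1$, and $d \leq d_0$, where $d_0 = d_0(A_0, B) > 0$ is sufficiently small.
\end{enumerate}
Then the following statements hold.
\begin{enumerate}
\item The problem \eqref{BVP} has exactly one weak solution $G$. It is bounded by a Gaussian.
\item Let $\Fin \geq 0$ be any function with $E(\Fin) < \infty$. Every weak solution $F$ of \eqref{IBVP} satisfies
\[
\lim_{t \to \infty} \| F(t) - G \|_{L^1(\O \times \R^3)} = 0.
\]
Moreover, with $C$ independent of $\Fin$, $F$ and $T > 0$,
\begin{gather*}
E(F(T)) \leq C (1 + E(\Fin)),\\
\int_0^T \big\| |v|^2 (F(t) - G) \big\|_{L^1(\O \times \R^3)}\,dt \leq C (1 + E(\Fin)) (1 + \sqrt{T}).
\end{gather*}
\end{enumerate}
\end{theorem}

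\begin{corollary} \label{cor:reg}
Let $0 < s < s_1 < 1$. Suppose that {\rm (I)} holds, with $\delta_0$ depending also on $s$ and $s_1$, and that $|F_0(x_1, v) - F_0(x_2, v)| \leq \delta_0 |x_1 - x_2|^{s_1} M^{1 - \delta_0}$ on $\Gamma^-$. Then every weak solution of \eqref{BVP} belongs to $L^2(\R^3; H^s(\O))$.
\end{corollary}

Condition (I) covers incoming Maxwellians whose density, velocity and temperature vary slightly along $\p\O$. Condition (II) describes data far from equilibrium at a large Knudsen number. To our knowledge, Theorem \ref{main} is the first result for the full three-dimensional equation in which a nonequilibrium stationary state is shown to be unique among weak solutions, or to attract large solutions. Its counterparts for fluids are the universal stability theorem of Serrin \cite{Ser} and the theorem of Feireisl, Lu and Sun \cite{FLS}. In case (I), the existence and the regularity of one solution are taken from \cite{Kaw}. We do not treat soft potentials. Nor do we treat large data in large domains, where uniqueness is not to be expected; compare \cite{AN05}.

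The proof has four steps. The first one is an inequality in the velocity variable. Let
\[
\cD(F) := \int \big( \sqrt{FF_*} - \sqrt{F'F_*'} \big)^2\,d\Xi \leq D(F).
\]

\begin{lemma} \label{lem:Hellinger}
There is a constant $C_1 = C_1(B)$ with the following property. For every $F \geq 0$ with $\la{v}^2 F \in L^1(\R^3)$ there is a function $\tM$, which is either zero or a Maxwellian with $\| F^{1/2} - \tM^{1/2} \|_{L^2} \leq \frac14 \| \tM^{1/2} \|_{L^2}$, such that
\begin{equation} \label{Hellinger}
\iint |v - v_*|^\gamma (F + \tM) \big( F_*^{1/2} - \tM_*^{1/2} \big)^2\,dv_* dv \leq C_1 \cD(F).
\end{equation}
\end{lemma}

The constant depends on no bound for $F$. The analogous inequality for the relative entropy, Cercignani's conjecture, is false \cite{BC}. In Lemma \ref{lem:Hellinger} the distance is weaker, and $\tM$ need not have the moments of $F$.

In the second step we build a Lyapunov functional. The relative entropy $H(F\,|\,G)$ is unsuitable, because its derivative contains an error which is quadratic in the density of $F$. We instead take a Maxwellian $\mu$ lying above $G$, and measure the entropy of $\mu + (F - G)$ relative to $\mu$. For $A \geq 1$, $0 < \e \leq 1/2$ and $0 < r \leq 1/2$, we call a pair $(\mu, G)$ of functions of $v$ \emph{$(A, \e, r)$-admissible} if $\mu = a_0 e^{-a_2 |v|^2}$ with $a_0, a_2 \in [A^{-1}, A]$ and
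\begin{equation} \label{admissible}
\begin{gathered}
G \geq 0, \qquad \e \mu \leq m := \mu - G \leq A \e \la{v}^2 \mu,\\
G \geq \underline{G} := A^{-1} e^{-A|v|^2} \quad \mbox{ for } r \leq |v| \leq 1/r.
\end{gathered}
\end{equation}
Given $F \geq 0$ and $y \in \R^3$, we define
\begin{equation} \label{defs}
\begin{gathered}
\hF := F + m, \qquad \ell := \log \frac{\hF}{\mu}, \qquad \chi(v, \ell) := \min \left\{ 1, \frac{\max\{\ell, -1\}}{\la{v}} \right\},\\
\zeta := \int_\mu^{\hF} \chi \Big( v, \log \frac{a}{\mu} \Big)\,da, \qquad \vp := v \chi(v, \ell), \qquad \psi := \ell - y \cdot \vp.
\end{gathered}
\end{equation}
The density of our functional is
\begin{equation} \label{eta}
\eta := H(\hF\,|\,\mu) - \lambda (x \cdot v) \zeta, \qquad \lambda > 0.
\end{equation}
For $F$ near $G$, the second term corresponds to the weight $x \cdot v/\la{v}$ which Deng and Duan \cite{DD} used for the perturbative inflow problem. For large $F$ it becomes the virial $(x \cdot v) F$, which collisions conserve. Formally, $\int (\p_t + v \cdot \nabla_x) \eta\,dv = -\cP_{\lambda x} - \lambda \cN$, where
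\[
\cP_y := \frac14 \int (FF_* - F'F_*' - GG_* + G'G_*')\,\Delta\psi\,d\Xi, \qquad \cN := \int |v|^2 \zeta\,dv,
\]
and $\Delta\psi := \psi + \psi_* - \psi' - \psi_*'$.

\begin{lemma} \label{lem:production}
For each $A \geq 1$ there are $r = r(A, B)$ and $C_2 = C_2(A, B)$ such that
\[
\cP_y \geq -C_2 \big( |y|^2 + \e^{1/4} \big) \cN
\]
whenever $(\mu, G)$ is $(A, \e, r)$-admissible, $|y| \leq 1/32$, $F \geq 0$, $\la{v}^2 F \in L^1(\R^3)$ and $D(F) < \infty$.
\end{lemma}

The difficulty is that $\cN$ controls the pressure but not the density. This reflects the possibility that a cold and dense lump of gas stays in $\O$ for a very long time. It is for such states that we need Lemma \ref{lem:Hellinger}.

The third step turns Lemma \ref{lem:production} into a stability criterion.

\begin{lemma} \label{lem:criterion}
Let $A \geq 1$ and $r = r(A, B)$. There is $c_3 = c_3(A, B) > 0$ with the following property. Suppose that $G$ is a mild solution of \eqref{BVP}, that for a fixed $\mu$ the pair $(\mu, G(x, \cdot))$ is $(A, \e, r)$-admissible for a.e.~$x$, and that
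\begin{equation} \label{criterion}
\e^{1/4} d (1 + d) \leq c_3.
\end{equation}
Then every weak solution of \eqref{BVP} equals $G$, and the statement {\rm (2)} of Theorem \ref{main} holds.
\end{lemma}

The last step provides the solution $G$.

\begin{lemma} \label{lem:reference}
\begin{enumerate}
\item For every sufficiently small $\e > 0$ there is $\delta_0 > 0$ such that, under {\rm (I)}, the problem \eqref{BVP} has a mild solution which is $(12, \e, \sqrt\e)$-admissible with a fixed $\mu$.
\item For every $A_0 \geq 1$ there is $A \geq 1$ with the following property. For every $r \in (0, 1/2]$ there is $d_0 > 0$ such that, under {\rm (II)}, the problem \eqref{BVP} has a mild solution which is $(A, 1/2, r)$-admissible with a fixed $\mu$.
\end{enumerate}
\end{lemma}

Theorem \ref{main} follows from the last two lemmas. In case (I) we take $\e$ so small that $\sqrt\e \leq r(12, B)$ and \eqref{criterion} holds. In case (II) we take $r = r(A, B)$ and decrease $d_0$ until \eqref{criterion} holds. Since $0 \leq G \leq \mu$, the function $G$ is itself a weak solution by Proposition \ref{prop:automatic}.

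Section \ref{sec:pre} collects elementary estimates. Lemmas \ref{lem:Hellinger}, \ref{lem:production} and \ref{lem:criterion} are proved in Sections \ref{sec:Hellinger}, \ref{sec:production} and \ref{sec:stability}, respectively. Section \ref{sec:reference} contains the proofs of Lemma \ref{lem:reference} and Corollary \ref{cor:reg}. The entropy inequality is discussed in the appendix.

\section{Preliminaries} \label{sec:pre}

In Sections \ref{sec:pre}--\ref{sec:production} all functions depend on velocity only, $(\mu, G)$ is admissible and $|y| \leq 1/32$. The positive constants $c$ and $C$ depend only on $A$ and $B$, and further dependence is shown by a subscript. We put
\begin{gather*}
w := \mu^{1/2}, \qquad g := F - G = \hF - \mu, \qquad z := (\hF^{1/2} - \mu^{1/2})^2,\\
P := FF_*, \qquad \hP := \hF \hF_*, \qquad p := \int |v|^2 F\,dv, \qquad \vartheta := |y|^2 + \e^{1/4} \leq 2.
\end{gather*}
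For a function $U$ of $(v, v_*)$ we write $U' := U(v', v_*')$.

\subsection{Estimates for $d\Xi$}

The measure $d\Xi$ is invariant under the exchange $(v, v_*) \leftrightarrow (v', v_*')$ and under the exchange $(v, v') \leftrightarrow (v_*, v_*')$. These generate a group of four \emph{symmetries}, which moves any of the four velocities to any position.

\begin{proposition} \label{prop:cap}
For $u \in \R^3$, $\varrho > 0$ and $0 < a < 2$, we have
\begin{gather}
\int \big( \one_{|v' - u| \leq \varrho} + \one_{|v_*' - u| \leq \varrho} \big)\,b\,d\omega \leq \frac{C \varrho^2}{|v - v_*|^2}, \label{cap}\\
\int \big( |v'|^{-a} + |v_*'|^{-a} \big)\,b\,d\omega \leq \frac{C_a}{|v - v_*|^a}. \label{cap2}
\end{gather}
Moreover, for every $U = U(v, v_*) \geq 0$,
\begin{equation} \label{Holder}
\int (U')^{3/4} (F w_*)^{1/4}\,d\Xi \leq C \Big( \int U\,d\Xi \Big)^{3/4} p^{1/4}.
\end{equation}
\end{proposition}

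\begin{proof}
Under the measure $\cos\theta\,d\omega$, both $v'$ and $v_*'$ are uniformly distributed on the sphere with diameter $[v, v_*]$. A ball of radius $\varrho$ cuts an area at most $4\pi\varrho^2$ out of any sphere. This gives \eqref{cap}, and \eqref{cap2} follows by integration in $\varrho$. By H\"older's inequality and a symmetry, the left side of \eqref{Holder} is at most
\[
\Big( \int U \frac{|v - v_*|^{2/3}}{|v'|^{2/3}}\,d\Xi \Big)^{3/4} \Big( \int \frac{|v|^2 F w_*}{|v - v_*|^2}\,d\Xi \Big)^{1/4}.
\]
We apply \eqref{cap2} to the first factor, and $\int |v - v_*|^{\gamma - 2} w_*\,dv_* \leq C$ to the second.
\end{proof}

\subsection{Properties of $\vp$ and $\zeta$}

We call a velocity $v$ \emph{high} if $\ell(v) \geq \la{v}$, and \emph{low} otherwise. Since
\[
\vp = \frac{v}{\la{v}} \min\{ \la{v}, \max\{\ell, -1\} \},
\]
$\vp$ is a Lipschitz function of $(v, \ell)$, with constant $2$ in $v$ and $1$ in $\ell$. It satisfies
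\begin{equation} \label{phi}
\begin{gathered}
|\vp| \leq \min\big\{ |v|, |\max\{\ell, -1\}| \big\},\\
|\vp - v| \leq \min\big\{ 2|v| \one_{v\ \rm low}, (\la{v} - \ell)_+ \big\}.
\end{gathered}
\end{equation}
By \eqref{admissible} and the definition of low velocities,
\begin{equation} \label{low}
m e^{\la{v}} \leq C \e w \quad \mbox{ for all } v, \qquad \hF e^{4|v|} \leq C w \quad \mbox{ for low } v.
\end{equation}
For $\zeta$ we have
\begin{equation} \label{zeta}
\frac{c z}{\la{v}} \leq \zeta \leq |g|, \qquad \zeta \geq \hF - \mu e^{\la{v}}, \qquad |v| \zeta \leq H(\hF\,|\,\mu).
\end{equation}
Indeed, $\la{v} \zeta/\mu \geq \int_1^{\hF/\mu} \min\{1, \max\{\log a, -1\}\}\,da$, and this integral is comparable to $z/\mu$. The other bounds hold because $|\chi| \leq 1$, $\chi = 1$ for $\ell \geq \la{v}$, and $|v||\chi| \leq |\ell|$. It follows that
\begin{equation} \label{N}
\begin{gathered}
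p \leq \cN + C, \qquad \int_{|v| \geq r} \la{v} z\,dv \leq C_r \cN,\\
\int |v|^2 |g|\,dv \leq C (\cN + \cN^{1/2}).
\end{gathered}
\end{equation}
For the last bound, note that $|g| \leq 2\zeta$ if $\hF \geq 2\mu e^{\la{v}}$, and $|g| \leq C (\zeta w)^{1/2}$ otherwise.

We next check that $\cP_y$ is well defined. We write
\begin{equation} \label{psi0}
\psi = \log \frac{F}{\mu e^{y \cdot v}} + \psi_0, \qquad \psi_0 := \log \frac{\hF}{F} + y \cdot (v - \vp).
\end{equation}
If $D(F) < \infty$, then $P$ and $P'$ vanish together almost everywhere. Products with $P$ or $P'$ are set equal to zero there.

\begin{proposition} \label{prop:integrable}
If $\la{v}^2 F \in L^1$ and $D(F) < \infty$, then
\begin{gather}
\int |\psi_0| (P + P')\,d\Xi \leq C D(F) + C \int \la{v} F\,dv, \label{int1}\\
\int |\psi| |Q(G, G)|\,dv \leq C \e^{1/4} (1 + p). \label{int2}
\end{gather}
The integral defining $\cP_y$ converges absolutely, and
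\begin{equation} \label{Py}
\begin{split}
\cP_y &= \frac12 \int_{P > P'} (P - P') \Delta\psi\,d\Xi + \int \psi\,Q(G, G)\,dv\\
&= D(F) - \int \psi_0\,Q(F, F)\,dv + \int \psi\,Q(G, G)\,dv.
\end{split}
\end{equation}
\end{proposition}

\begin{proof}
We have $|\psi_0| \leq \psi_1 := \log(\hF/F) + |v| \one_{v\ \rm low}$, and $F(e^{\psi_1} - 1) \leq Cw$ by \eqref{low}. Young's inequality gives $P' \psi_1 \leq H(P'\,|\,P) + P(e^{\psi_1} - 1)$. Since $H(P'\,|\,P) \leq (P - P') \log(P/P')$, we get \eqref{int1}.

From $|GG_* - \mu\mu_*| \leq C\e w w_*$ we obtain $|Q(G, G)| \leq C \e \la{v} w$. Also
\[
|\psi| \leq 2|\ell| \leq 2 \log(1/\e) + C\la{v}^2 + C F^{1/2},
\]
and $\int \la{v} w F^{1/2}\,dv \leq C p^{1/2}$ because $|v|^{-2}$ is locally integrable. This proves \eqref{int2}, and also $\int |\psi| \mu \mu_*\,d\Xi < \infty$. The usual symmetrization is now legitimate and gives \eqref{Py}.
\end{proof}

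\subsection{Properties of $\Theta$}

For $a > 0$ and $q \geq 0$ let
\[
\Theta(a, q) := \min\{ a^{3/4} q^{1/4}, q^2/a \},
\]
and let $\Theta(0, q) := 0$. The function $\Theta$ increases with $q$, and
\begin{equation} \label{Theta}
\Theta(a, q) \leq \min\{ q, a^{1/4} q^{3/4} \}, \qquad \Theta(a, Kq) \leq \max\{K^{1/4}, K^2\}\,\Theta(a, q).
\end{equation}

\begin{proposition} \label{prop:log}
For $a > a' \geq 0$ and $q > 0$, we have
\[
(a - a') \log \frac{a}{a' + q} \geq \frac12 \big( \sqrt{a} - \sqrt{a'} \big)^2 - C \Theta(a, q).
\]
\end{proposition}

\begin{proof}
If $a - a' \geq 2q$, the logarithm is at least $\log \frac{2a}{a + a'} \geq \frac{a - a'}{2a}$, which suffices. Otherwise $(\sqrt{a} - \sqrt{a'})^2 \leq \min\{a, 4q^2/a\} \leq 4\Theta(a, q)$, and the left side is at least $-\min\{a, 2q\} \log(1 + q/a) \geq -C\Theta(a, q)$.
\end{proof}

\section{Distance to the Maxwellians} \label{sec:Hellinger}

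We prove Lemma \ref{lem:Hellinger} by combining compactness with a spectral gap, as Bianchi and Egnell \cite{BE} did for the Sobolev inequality. The link between Boltzmann's functional equation and Strichartz norms is familiar from Foschi \cite{Fos}. For complex valued $f$ let
\[
S_\gamma(f) := \int |ff_* - f'f_*'|^2\,d\Xi, \qquad I_\gamma(f) := \iint |v - v_*|^\gamma |ff_*|^2\,dv_* dv.
\]
We denote by $S_0$ and $I_0$ the same quantities with $\gamma = 0$ and the same $b$.

\begin{proposition} \label{prop:two_balls}
For $u \in \R^3$ and $R \geq 2\varrho > 0$,
\begin{equation} \label{two_balls}
\iint_{|v - u| \leq \varrho,\ |v_* - u| \geq R} |v - v_*|^\gamma |ff_*|^2\,dv_* dv \leq C S_\gamma(f) + C \frac{\varrho^2}{R^2} I_\gamma(f).
\end{equation}
Moreover, $S_0(\mathcal F f) = S_0(f)$ for the unitary Fourier transform $\mathcal F$.
\end{proposition}

\begin{proof}
We use $|ff_*|^2 \leq 2|ff_* - f'f_*'|^2 + 2|f'f_*'|^2$. By a symmetry, the contribution of the last term is at most $2 \int |ff_*|^2 \one_{|v' - u| \leq \varrho} \one_{|v - v_*| \geq R/2}\,d\Xi$, and \eqref{cap} applies.

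The second claim is a form of Bobylev's identity \cite{Bob}. We have $S_0(f) = 2 (f \otimes f, \mathcal A (f \otimes f))_{L^2(\R^6)}$ with $\mathcal A U := \int (U - U')\,b\,d\omega$. The operator $\mathcal A$ acts only on the direction of $v - v_*$, and it commutes with rotations. Hence it is a scalar on each subspace on which the dependence on this direction is a spherical harmonic of a fixed degree. The Fourier transform preserves these subspaces, so it commutes with $\mathcal A$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:Hellinger}]
Suppose that for each $j$ the statement with $C_1 = j$ fails for some $F_j = f_j^2$, $f_j \geq 0$. The choice $\tM = 0$ shows that $S_\gamma(f_j) < I_\gamma(f_j)/j$. The statement is invariant under translations, dilations and multiplication by constants. We may therefore assume that
\[
\| f_j \|_{L^2} = 1, \qquad \int_{|v| \leq 1} f_j^2\,dv = \sup_u \int_{|v - u| \leq 1} f_j^2\,dv = \frac12.
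\]

We first show tightness. By \eqref{two_balls} with $u = 0$, $\varrho = 1$ and $R \geq 2$,
\[
\int_{|v| \geq R} |v|^\gamma f_j^2\,dv \leq C (j^{-1} + R^{-2}) I_\gamma(f_j).
\]
Since $I_\gamma(f_j) \leq 2R^\gamma + 2\int_{|v| \geq R} |v|^\gamma f_j^2\,dv$, the sequence $I_\gamma(f_j)$ is bounded. Thus $S_\gamma(f_j) \to 0$ and
\begin{equation} \label{tight}
\limsup_{j \to \infty} \int_{|v| \geq R} \la{v}^\gamma f_j^2\,dv \leq C R^{-2}.
\end{equation}
Next, \eqref{two_balls} with $R = 1$ gives $\sup_u \int_{|v - u| \leq \varrho} f_j^2\,dv \leq o(1) + C\varrho^2$ for $\varrho \leq 1/2$. Splitting at $|v - v_*| = \varrho$, we get $S_0(f_j) \leq \varrho^{-\gamma} S_\gamma(f_j) + o(1) + C\varrho^2$. Hence $S_0(f_j) \to 0$.

Passing to a subsequence, let $f_j \rightharpoonup f$ in $L^2$. We claim that $f \neq 0$. The set $\Sigma := \{ |v - v_*| \geq 1,\ |v|^2 + |v_*|^2 \leq R^2 \}$ is invariant under collisions. For a large fixed $R$ and all large $j$, the normalization and \eqref{tight} give $\iint_\Sigma f_j^2 f_{j*}^2\,dv_* dv \geq 1/4$. Therefore
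\[
\int_\Sigma f_j f_{j*} f_j' f_{j*}'\,d\Xi \geq \int_\Sigma f_j^2 f_{j*}^2\,d\Xi - \frac12 S_\gamma(f_j) \geq c.
\]
On $\Sigma$, the measure $d\Xi$ is at most a constant times the hard sphere measure. The latter is a multiple of
\[
\delta(v + v_* - v' - v_*')\,\delta(|v|^2 + |v_*|^2 - |v'|^2 - |v_*'|^2)\,dv dv_* dv' dv_*'.
\]
By Plancherel's theorem, $u_j(t, x) := \int_{|v| \leq R} e^{i(x \cdot v + t|v|^2)} f_j\,dv$ thus satisfies $\| u_j \|_{L^4(\R^4)} \geq c$. The Strichartz estimate \cite{Str} gives $\| u_j \|_{L^{10/3}(\R^4)} \leq C \| f_j \|_{L^2} = C$. Consequently $\int_{|v| \leq R} f_j\,dv \geq \| u_j \|_{L^\infty} \geq c$, which proves the claim.

Since $\mathcal F f_j \rightharpoonup \mathcal F f \neq 0$, there is $\varrho$ with $\liminf_j \int_{|v| \leq \varrho} |\mathcal F f_j|^2 > 0$. We apply Proposition \ref{prop:two_balls} to $\mathcal F f_j$, with $\gamma = 0$, and find that $\limsup_j \int_{|v| \geq R} |\mathcal F f_j|^2 \to 0$ as $R \to \infty$. By the Kolmogorov--Riesz theorem and \eqref{tight}, $f_j \to f$ in the norm $\| \cdot \|_\gamma := \| \la{v}^{\gamma/2} \cdot \|_{L^2}$.

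We now identify $f$. We have $S_0(f) = 0$ and $b > 0$. Hence $f^2 \otimes f^2$ is invariant under the exchange of the $\omega$-components of $v$ and $v_*$ for a.e.~$\omega$, and by continuity in $L^1$ for every $\omega$. If a random vector $V$ has density $f^2$, it follows that $V \cdot \omega$ is independent of $V - (V \cdot \omega)\omega$ for every $\omega$. The Kac--Bernstein theorem \cite[III.4 and XV.8]{Fel} states that two independent random variables whose sum and difference are independent are normal with the same variance. Thus $f^2$ is a Maxwellian.

Finally, let $\tM_j$ minimize $\| f_j - \tM^{1/2} \|_{L^2}$ among the Maxwellians whose parameters lie in a compact neighborhood of those of $f^2$. The parameters of $\tM_j$ converge to those of $f^2$. So $h := f_j - \tM_j^{1/2}$ satisfies $\| h \|_\gamma \to 0$, and for large $j$ it is orthogonal to $\tM_j^{1/2}$, $v \tM_j^{1/2}$ and $|v|^2 \tM_j^{1/2}$. Normalizing once more, we may assume that $\tM_j = M$. Then
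\[
f_j f_{j*} - f_j' f_{j*}' = (MM_*)^{1/2} \Delta(h M^{-1/2}) + (hh_* - h'h_*').
\]
The coercivity of the linearized collision operator \cite{Grad} states that, for such orthogonal $h$, the first term has norm at least $c \| h \|_\gamma$ in $L^2(d\Xi)$. The second has norm at most $C \| h \|_{L^2} \| h \|_\gamma$. Hence $\| h \|_\gamma^2 \leq C S_\gamma(f_j)$ for large $j$. The left side of \eqref{Hellinger} is at most $C \| h \|_\gamma^2$, and this contradicts the choice of $F_j$.
\end{proof}

We shall use Lemma \ref{lem:Hellinger} through the following consequence. Let
\begin{equation} \label{J}
J := \min \left\{ (P')^{3/4} (F w_*)^{1/4},\ \frac{F w_*^2}{w_* + F_*} \right\}.
\end{equation}
The trivial bound for $\int J\,d\Xi$ involves the density of $F$. The point is to replace it by the pressure.

\begin{corollary} \label{cor:J}
For every $\delta > 0$, we have $\int J\,d\Xi \leq \delta \cD(F) + C_\delta\,p$.
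\end{corollary}

\begin{proof}
Let $\tM$ be given by Lemma \ref{lem:Hellinger}, let $h := F^{1/2} - \tM^{1/2}$, and let $K \geq 1$. Since $\tM \tM_*$ is invariant under collisions,
\[
P' \leq 2 \tM \tM_* + U', \qquad U := 4(F h_*^2 + h^2 \tM_*), \qquad \int U\,d\Xi \leq C \cD(F).
\]
Where $\tM_* \leq K w_*$, the first bound in \eqref{J} gives
\[
J \leq C_K (F + \tM)\,\Theta(\tM_*, w_*) + (U')^{3/4} (F w_*)^{1/4}.
\]
Where $\tM_* > K w_*$, either $F_* \geq \tM_*/4$ or $h_*^2 \geq \tM_*/4 \geq K w_*/4$. The second bound then gives $J \leq 4 F\,\Theta(\tM_*, w_*) + 4 F h_*^2/K$. By \eqref{Holder},
\begin{equation} \label{J2}
\begin{split}
\int J\,d\Xi \leq {}& C \cD(F)^{3/4} p^{1/4} + \frac{C}{K} \cD(F)\\
&+ C_K \int \la{v} (F + \tM)\,dv \int \la{v} \Theta(\tM, w)\,dv.
\end{split}
\end{equation}
It remains to bound the product of the last two integrals by $Cp$ when $\tM \neq 0$. Write $\tM = \rho (2\pi T)^{-3/2} e^{-|v - u|^2/(2T)}$. For a small absolute $c$, the set $\{ |v|^2 \geq c(|u|^2 + T) \}$ carries a quarter of the mass of $\tM$. As $\| h \|_{L^2} \leq \rho^{1/2}/4$, the mass of $F$ on this set is at least $\rho/16$. Thus $\rho(|u|^2 + T) \leq Cp$. Since also $\int F\,dv \leq 2\rho$, we get $\int \la{v} (F + \tM)\,dv \leq C(\rho + p)$. It therefore suffices to show that
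\[
\int \la{v} \Theta(\tM, w)\,dv \leq C \min\{1, T\}.
\]
The bound by $C$ follows from $\Theta(\tM, w) \leq w$. If $T \leq 1/(2A)$, then $\log(\tM/w) = a - k|v - u_0|^2$ for some $a \in \R$, $u_0 \in \R^3$ and $k \geq 1/(4T)$. Moreover $\Theta(\tM, w) \leq w \exp(-\frac34 |\log(\tM/w)|)$. The integral of $\la{v} w$ over any sphere of radius $\varrho$ is at most $C \min\{\varrho^2, 1\} \leq C\varrho$. So the integral in question is at most
\[
C \int_0^\infty e^{-\frac34 |a - k\varrho^2|} \varrho\,d\varrho \leq \frac{C}{k} \leq CT.
\]
We conclude by taking $K$ large in \eqref{J2} and using Young's inequality.
\end{proof}

\section{Entropy production estimate} \label{sec:production}

This section is devoted to Lemma \ref{lem:production}. We put
\[
k := m g_* + m_* g, \qquad \tP := \hP - k = FF_* + \mu\mu_* - GG_* \geq 0.
\]
Then $\cP_y = \frac14 \int X\,d\Xi$ with $X := (\tP - \tP') \Delta\psi$. We begin with a pointwise bound.

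\begin{lemma} \label{lem:pointwise}
We have $X \geq -C \vartheta Z$, where $Z := z w_* + z_* w + z' w_*' + z_*' w'$.
\end{lemma}

\begin{proof}
Let $R := |k| \log(1 + |k|/\hP)$. Since $m \leq \hF$ and $|g| \leq \hF/\e$, we have $|k| \leq 2\hP/\e$. Also $\min\{ m_*|g|, m_*^2 g^2/\hP \} \leq m_* \min\{|g|, g^2/\hF\} \leq 6 m_* z$. Hence
\begin{equation} \label{R}
R \leq C \log(1/\e) \min\{ |k|, k^2/\hP \} \leq C \e^{1/4} (z w_* + z_* w).
\end{equation}
Put $s := |\Delta\vp|$ and $\kappa := |y| s$, and note that $\Delta\ell = \log(\hP/\hP')$.

Suppose first that $\kappa \leq |\Delta\ell|$. Then $\Delta\psi$ lies between $0$ and $2\Delta\ell$. By symmetry we need only consider the case $\hP > \hP'$ and $\tP < \tP'$. With $\bar k := \max\{|k|, |k'|\}$, both $\hP - \hP'$ and $\tP' - \tP$ are then at most $2\bar k$. If $\hP \leq 2\hP'$, we get
\[
(\tP' - \tP) \Delta\ell \leq 2 \bar k \min\{ 1, 4\bar k/\hP \} \leq C(R + R').
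\]
If $\hP > 2\hP'$, then $\hP \leq 4 \bar k \leq C(R + R')$. Using $a \log(\hP/a) \leq \hP$ for $a = \hP'$ and $a = |k'|$, we get
\[
(\tP' - \tP) \Delta\ell \leq (\hP' + |k'|) \log(\hP/\hP') \leq 2\hP + R' \leq C(R + R').
\]
By \eqref{R}, the lemma holds in this case.

Suppose now that $|\Delta\ell| < \kappa$. Then $|\Delta\psi| \leq 2\kappa$ and $\max\{\hP, \hP'\} \leq e^\kappa \min\{\hP, \hP'\}$. Distinguishing whether or not $|k| \leq (e^\kappa - 1)\hP$, we see that $\kappa |k| \leq \kappa (e^\kappa - 1) \hP + R$. Hence
\[
|X| \leq 2\kappa \big( |\hP - \hP'| + |k| + |k'| \big) \leq C \kappa^2 e^{2\kappa} \min\{\hP, \hP'\} + 2(R + R').
\]
It remains to show that
\begin{equation} \label{claim}
s^2 e^{s/16} \min\{\hP, \hP'\} \leq CZ \quad \mbox{ whenever } |\Delta\ell| \leq s/2.
\end{equation}
This statement is unchanged if we exchange the pairs $(v, v_*)$ and $(v', v_*')$, or the two members of either pair.

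Assume that $\ell < 1$ at both members of one pair. Then $\min\{\hP, \hP'\} \leq e^2 \mu\mu_*$. We relabel so that $L := |\max\{\ell, -1\}|$ is largest at $v$. By \eqref{phi}, $s \leq 4L$. Since $L^2 e^{L/4} \leq C(e^{\ell/2} - 1)^2 = Cz/\mu$, we obtain \eqref{claim}.

Otherwise each pair is of one of two types. Either both members are high, or, after relabeling, the unstarred member has $\ell \geq 1$ and the starred member is low. Note that $\hF \leq Cz$ where $\ell \geq 1$, and that $s^2 e^{s/16} \leq C e^{s/8}$. If both pairs are of the first type, then $s = 0$ by conservation of momentum.

Let both pairs be of the second type. We have $|v - v'| = |v_* - v_*'|$ and $|\ell - \ell'| \leq |\ell_*| + |\ell_*'| + s/2$. The Lipschitz property of $\vp$ and \eqref{phi} give
\[
s \leq |\vp - \vp'| + |\ell_*| + |\ell_*'| \leq 2 \big( |v_*| + |\ell_*| + |v_*'| + |\ell_*'| \big) + \frac{s}{2}.
\]
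Since $\hF_* e^{|v_*| + |\ell_*|} \leq \mu_* e^{3\la{v_*}} \leq C w_*$, and likewise at $v_*'$, it follows that $e^{s/8} (\hP \hP')^{1/2} \leq C (z w_* z' w_*')^{1/2} \leq CZ$.

Finally, let $(v, v_*)$ be of the second type and $(v', v_*')$ of the first. Then $\ell' + \ell_*' \geq \la{v'} + \la{v_*'} \geq \la{v}$, and hence $\ell \geq \la{v} - \la{v_*} - s/2$. By \eqref{phi},
\[
s \leq |\vp - v| + |\vp_* - v_*| \leq 3\la{v_*} + \frac{s}{2}.
\]
Therefore $e^{s/8} \hP \leq C z w_*$ by \eqref{low}. This proves \eqref{claim}.
\end{proof}

Lemma \ref{lem:pointwise} gives $\cP_y \geq -C\vartheta \int \la{v} z\,dv$. By \eqref{N}, only the velocities near zero remain to be controlled. When $\cN$ is small, we use their collisions with the background $G$.

\begin{lemma} \label{lem:small}
There are $r \in (0, 1/2]$ and $n_0 > 0$, depending only on $A$ and $B$, such that $\cP_y \geq -C\vartheta\cN$ whenever $(\mu, G)$ is $(A, \e, r)$-admissible and $\cN \leq n_0$.
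\end{lemma}

\begin{proof}
For $0 < r \leq 1/2$ and $0 < \sigma < 1$, we define two sets of collisions:
\begin{align*}
\cK &:= \{ |v| < r,\ \ r \leq |v_*|, |v'|, |v_*'| \leq 1/r \},\\
\cU &:= \cK \cap \{ z_* \leq \sigma^2,\ \ z_* + z' + z_*' + z'z_*' \leq \sigma^2 z \}.
\end{align*}
We claim that, if $\sigma = \sigma(r)$ is small enough, then
\begin{equation} \label{positive}
X \geq c\,z\,\underline{G}_* \quad \mbox{ on } \cU,
\end{equation}
with $c$ independent of $r$.

We have $|g| \leq C(z^{1/2} + z)$ at all velocities, and $|g| \geq c(z^{1/2} + z)$ for $|v| \leq 1$. Hence, on $\cU$, $|g_*| \leq C\sigma$ and $|g_*| + |g'| + |g_*'| + |g'g_*'| \leq C\sigma|g|$. Thus
\[
\tP - \tP' = gG_* + gg_* + Gg_* - G'g_*' - g'G_*' - g'g_*' = g\,(G_* + O(\sigma)).
\]
Since $G_* \geq \underline{G}_* \geq c_r$, the claim follows once we show that
\begin{equation} \label{sign}
\sgn(g) \Delta\psi \geq c \min\{1, z^{1/2}\} \quad \mbox{ on } \cU.
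\end{equation}
Let $K > A$. If $z \geq K$, then $g > 0$, and $\hP \geq c_r z$ for small $\sigma$. Also $\hP' \leq C + C\sigma^2 z$, so that $\hP'/\hP \leq C_r(K^{-1} + \sigma^2)$. As $|\Delta\vp| \leq 4/r$ on $\cK$, we get $\Delta\psi \geq 1$ by fixing $K = K(r)$ large and taking $\sigma$ small. If $z < K$, then $z_*, z', z_*' \leq \sigma^2 K$. Since $\mu \geq c_r$ at all four velocities, for small $\sigma$ we have $|\psi_*| + |\psi'| + |\psi_*'| \leq C_r \sigma z^{1/2}$. On the other hand, $\sgn(g) \psi \geq |\ell|/2 \geq c \min\{1, z^{1/2}\}$. Decreasing $\sigma$ once more, we obtain \eqref{sign}.

Put
\[
X_0 := \int_\cU X\,d\Xi \geq 0, \qquad Y := \int_{\cU^c} z w_*\,d\Xi < \infty, \qquad Z_0 := \int_{|v| < r} z\,dv.
\]
The four images of $\cU$ under the symmetries are disjoint, and $X$ is invariant under them. We apply Lemma \ref{lem:pointwise} outside these images and obtain
\begin{equation} \label{XY}
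\cP_y \geq X_0 - C\vartheta Y.
\end{equation}
We split $Y$ into four parts.
\begin{itemize}
\item The set $\{|v| \geq r\}$ contributes at most $C_r \cN$, by \eqref{N}.
\item On $\{|v| < r\} \setminus \cK$, either one of $|v_*|$, $|v'|$, $|v_*'|$ is less than $r$, or $|v_*| \geq 1/(2r)$. By \eqref{cap} and the decay of $w_*$, this set contributes at most $C r^2 Z_0$.
\item The set $\cK \cap \{z_* > \sigma^2\}$ contributes at most $C_r \cN Z_0$, by Chebyshev's inequality and \eqref{N}.
\item On the rest of $\cK \setminus \cU$ we have $z \leq \sigma^{-2}(z_* + z' + z_*' + z'z_*')$. By the symmetries and \eqref{N}, the contribution is at most $C_r(\cN + \cN^2)$.
\end{itemize}
So $Y \leq C r^2 Z_0 + C_r \cN$ if $\cN \leq n_0(r)$. Moreover, \eqref{positive} and $\underline{G} \leq Cw$ give
\[
Z_0 \leq C \int z\,\underline{G}_*\,d\Xi \leq C(X_0 + Y).
\]
For small $r$, these two estimates yield $Y \leq C r^2 X_0 + C_r \cN$. We insert this in \eqref{XY}. Since $\vartheta \leq 2$, we can fix $r$ so small that the total coefficient of $X_0$ is nonnegative.
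\end{proof}

When $\cN$ is not small, we use the dissipation of $F$ itself.

\begin{lemma} \label{lem:large}
We have $\cP_y \geq -C\vartheta(1 + p)$.
\end{lemma}

\begin{proof}
We start from the first formula in \eqref{Py}, whose last term is covered by \eqref{int2}. Consider a collision with $P > P'$, and put $\kappa := |y| |\Delta\vp|$. If none of the four velocities is low, then $\kappa = 0$. Otherwise let $v_o$ be a low one of largest modulus. By conservation of momentum and \eqref{phi},
\[
\kappa \leq 8 |y| |v_o| \leq |v_o|/4.
\]
We have $\Delta\psi \geq \log (P/(e^\kappa \hP'))$ and $e^\kappa \hP' = P' + q_0 + q_1 + q_2 + q_3$, where
\begin{gather*}
q_0 := (e^\kappa - 1) P', \qquad q_1 := e^\kappa \one_{|v'| \leq 1} F' m_*', \qquad q_2 := e^\kappa \one_{|v_*'| \leq 1} F_*' m',\\
q_3 := e^\kappa \big( \one_{|v'| > 1} F' m_*' + \one_{|v_*'| > 1} F_*' m' + m' m_*' \big).
\end{gather*}
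Proposition \ref{prop:log} and \eqref{Theta} give
\begin{equation} \label{four}
(P - P') \Delta\psi \geq \frac12 \big( \sqrt{P} - \sqrt{P'} \big)^2 - C \sum_{i = 0}^3 \Theta(P, q_i).
\end{equation}
Let $\bar J$ be the sum of the four images of $J$ under the symmetries.

For $q_0$ we have $\Theta(P, q_0) \leq \kappa^2 e^{2\kappa} P' \leq C |y|^2 e^{|v_o|} \min\{P, P'\}$. The last expression is symmetric, so we may assume that $v_o = v_*$. By \eqref{low}, $e^{4|v_*|} F_* \leq C w_*$. Hence $e^{|v_*|} \min\{P, P'\}$ is bounded both by $C (P')^{3/4} (F w_*)^{1/4}$ and by $C F w_*^2/(w_* + F_*)$. Thus $\Theta(P, q_0) \leq C |y|^2 \bar J$.

If $|v'| \leq 1$, then all four velocities have modulus at most $\la{v_*'}$. So $q_1 \leq C \e F' w_*'$ by \eqref{low}. Since $P \geq F'F_*'$,
\[
\Theta(P, F' w_*') \leq \min \left\{ P^{3/4} (F' w_*')^{1/4},\ F' w_*',\ \frac{F' (w_*')^2}{F_*'} \right\} \leq 2 \bar J.
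\]
Therefore $\Theta(P, q_1) \leq C \e^{1/4} \bar J$. The same holds for $q_2$.

For $q_3$ we put $U := \one_{|v| > 1} F w_* + \one_{|v_*| > 1} F_* w + w w_*$, so that $\int U\,d\Xi \leq C(1 + p)$. If $\kappa = 0$ or $v_o \in \{v', v_*'\}$, then \eqref{low} gives $\Theta(P, q_3) \leq q_3 \leq C\e U'$. If $v_o = v_*$, it gives
\[
\Theta(P, q_3) \leq P^{1/4} (C \e e^\kappa U')^{3/4} \leq C \e^{3/4} (F w_*)^{1/4} (U')^{3/4},
\]
and the case $v_o = v$ is symmetric. By \eqref{Holder}, the integral of $\Theta(P, q_3)$ is at most $C \e^{3/4} (1 + p)$.

Integrating \eqref{four} over $\{P > P'\}$, we arrive at
\[
\cP_y \geq \frac18 \cD(F) - C\vartheta \Big( \int J\,d\Xi + 1 + p \Big).
\]
As $\vartheta \leq 2$, the lemma follows from Corollary \ref{cor:J} with a small $\delta = \delta(A, B)$.
\end{proof}

If $\cN > n_0$, then $1 + p \leq C\cN$ by \eqref{N}. Thus Lemmas \ref{lem:small} and \ref{lem:large} together prove Lemma \ref{lem:production}.

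\section{Uniqueness and global stability} \label{sec:stability}

We now prove Lemma \ref{lem:criterion}. Let
\[
c_1 := \min \left\{ \frac{1}{32}, \frac{1}{4C_2} \right\}, \qquad c_3 := \frac{c_1}{4C_2}, \qquad \lambda := \frac{c_1}{d(1 + d)}.
\]
We use the quantities \eqref{defs} at each point $x \in \O$, with $y := \lambda x$. Then $|y| \leq 1/32$, and \eqref{criterion} gives $C_2 (|y|^2 + \e^{1/4}) \leq \lambda/2$. By Lemma \ref{lem:production} and \eqref{zeta},
\begin{equation} \label{coercive}
\cP_{\lambda x} + \lambda \cN \geq \frac{\lambda}{2} \cN, \qquad \frac12 H(\hF\,|\,\mu) \leq \eta \leq 2 H(\hF\,|\,\mu),
\end{equation}
where $\eta$ is defined by \eqref{eta}. The next lemma justifies the Lyapunov inequality for weak solutions.

\begin{lemma} \label{lem:Lyapunov}
Every weak solution of \eqref{IBVP} satisfies
\begin{equation} \label{Lyapunov}
\iint \eta(T)\,dvdx + \frac{\lambda}{2} \int_0^T \int_\O \cN\,dxdt \leq \iint \eta(0)\,dvdx
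\end{equation}
for all $T > 0$. Every weak solution of \eqref{BVP} satisfies $\int_\O \cN\,dx = 0$.
\end{lemma}

\begin{proof}
Let $\cM := \mu e^{\lambda x \cdot v}$ and $\Phi := \eta - H(F\,|\,\cM)$. With $\psi_0$ as in \eqref{psi0}, we claim that, along almost every characteristic,
\begin{equation} \label{chain}
(\p_t + v \cdot \nabla_x) \Phi = \psi_0\,Q(F, F) - \psi\,Q(G, G) - \lambda |v|^2 (\zeta - F + \cM).
\end{equation}
By \eqref{entropy}, $D(F)$ is integrable on $(0, T) \times \O$. So by \eqref{int1}, \eqref{int2} and \eqref{zeta}, each term on the right of \eqref{chain} belongs to $L^1((0, T) \times \O \times \R^3)$. The chain rule applies to $\eta$, because $\hF \geq \e\mu$ and $\hF$ has derivative $Q(F, F) - Q(G, G)$. It also applies to $H(F + \sigma\,|\,\cM)$ for $\sigma > 0$. Along almost every characteristic, $\psi$ is bounded, $\psi_0 Q(F, F)$ is integrable, and $Q(F, F) = 0$ almost everywhere on $\{F = 0\}$. Hence $Q(F, F) \log F$ is integrable there, and we can let $\sigma \to 0$ by dominated convergence. This proves \eqref{chain}.

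The function $\Phi$ is integrable at $t = 0$. On $\Gamma^-$ we have $F = G$, so that $\eta = 0$ and $\Phi = -H(F_0\,|\,\cM)$ is integrable. We integrate \eqref{chain} over all characteristics in $(0, T) \times \O \times \R^3$ and add the result to \eqref{entropy}. The terms $\lambda |v|^2 (F - \cM)$ cancel, and the second formula in \eqref{Py} gives
\[
\iint \eta(T)\,dvdx + \int_0^T \int_{\Gamma^+} \eta\,d\xi dt + \int_0^T \int_\O (\cP_{\lambda x} + \lambda\cN)\,dxdt \leq \iint \eta(0)\,dvdx.
\]
Now \eqref{Lyapunov} follows from \eqref{coercive}. In the stationary case, we integrate \eqref{chain} over $\O \times \R^3$ and add the result to $\cR_\cM(F) \leq 0$. This gives $\int_{\Gamma^+} \eta\,d\xi + \frac{\lambda}{2} \int_\O \cN\,dx \leq 0$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:criterion}]
For a weak solution of \eqref{BVP}, Lemma \ref{lem:Lyapunov} and \eqref{N} give $F = G$.

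Let $F$ be a weak solution of \eqref{IBVP}. From now on the constants may depend on $\O$. Since $F \leq \hF \leq F + \mu$, the quantities $1 + \iint H(\hF\,|\,\mu)\,dvdx$ and $1 + E(F)$ are comparable. Thus \eqref{coercive} and \eqref{Lyapunov} yield
\begin{equation} \label{global}
\sup_{t > 0} E(F(t)) + \int_0^\infty \int_\O \cN\,dxdt \leq C(1 + E(\Fin)).
\end{equation}
Together with \eqref{N} and the Cauchy--Schwarz inequality, this gives both estimates in Theorem \ref{main} (2). It also gives $\int_{t - 1}^{t + 1} \| |v|^2 (F - G) \|_{L^1}\,dt' \to 0$ as $t \to \infty$. By \eqref{global}, the family $\{F(t)\}$ is uniformly integrable, so its mass in $\{|v| \leq \varrho\}$ is uniformly small for small $\varrho$. Therefore
\begin{equation} \label{averaged}
\lim_{t \to \infty} \int_{t - 1}^{t + 1} \| F(t') - G \|_{L^1}\,dt' = 0.
\end{equation}

To remove the time average, let $u := \log(1 + F) - \log(1 + G)$. Since $Q^+(F, F) \geq 0$ and $Q(G, G)$ is bounded, $(\p_t + v \cdot \nabla_x) u \geq -\nu_F - C$. This bounds $u(t, x, v)$ from above by its later values on the characteristic, and from below by its earlier values. Let $\Sigma \subset \O \times \R^3$ be compact. By \eqref{global}, the integral of $\nu_F(t)$ over a neighborhood of $\Sigma$ is bounded uniformly in $t$. Averaging the two bounds over time shifts in $(0, \sigma)$, we obtain for small $\sigma$
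\[
\int_\Sigma |u(t)|\,dvdx \leq \frac{1}{\sigma} \int_{t - \sigma}^{t + \sigma} \| F(t') - G \|_{L^1}\,dt' + C_\Sigma (1 + E(\Fin))\,\sigma.
\]
By \eqref{averaged}, $F(t) \to G$ in measure on $\Sigma$. Uniform integrability and the bound on the energy turn this into convergence in $L^1(\O \times \R^3)$.
\end{proof}

\section{The regular stationary solution} \label{sec:reference}

We finally prove Lemma \ref{lem:reference} and Corollary \ref{cor:reg}. Let $\tau(x, v) \leq d/|v|$ be the backward exit time. Mild solutions of \eqref{BVP} are the fixed points of
\begin{equation} \label{IE}
\begin{split}
\mathcal T G(x, v) := {}& e^{-\Lambda(\tau)} F_0(x - \tau v, v) + \int_0^\tau e^{-\Lambda(t)} Q^+(G, G)(x - tv, v)\,dt,\\
\Lambda(t) := {}& \int_0^t \nu_G(x - t'v, v)\,dt'.
\end{split}
\end{equation}

For the statement (1) we use the following result of Kawagoe \cite[Theorem 1.1, Lemmas 1.4 and 7.1]{Kaw}. Let $0 \leq \alpha < 1/2$ and $\| f \|_\alpha := \| \la{v}^3 e^{\alpha |v|^2} f \|_{L^\infty}$. If $F_0 = M + M^{1/2} f_0$ and $\| f_0 \|_\alpha$ is small enough, then \eqref{BVP} has a mild solution $G = M + M^{1/2} f$ with $\| f \|_\alpha \leq C_{\alpha, \O} \| f_0 \|_\alpha$. If in addition the $s_1$-H\"older difference quotients of $f_0$ in $x$ are small enough in the same norm, then $f \in L^2(\R^3; H^s(\O))$ for a given $s < s_1$.

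\begin{proof}[Proof of Lemma \ref{lem:reference} (1) and Corollary \ref{cor:reg}]
Let $0 < \e \leq 1/6$ and $\alpha := 1/2 - \e$. If $\delta_0 \leq \e/2$, then (I) implies $\| f_0 \|_\alpha \leq C_\e \delta_0$. For small $\delta_0$ we thus obtain a mild solution with
\[
|G - M| \leq \e M e^{\e |v|^2}.
\]
Let $\mu := (1 + 3\e) M e^{\e |v|^2}$. Then $|G| \leq \mu$ and $\e\mu \leq \mu - G \leq 4\e \la{v}^2 \mu$. For $|v| \leq \e^{-1/2}$ we have $G \geq M/2 \geq e^{-|v|^2}/12$.

It remains to show that $G \geq 0$. Let $N := \| G_-/w \|_{L^\infty} < \infty$, where $G_-$ is the negative part of $G$. Then $G'G_*' \geq -N w w_* (w' + w_*')$. By \eqref{cap}, $\int (w' + w_*')\,b\,d\omega \leq C|v - v_*|^{-2}$, and hence $Q^+(G, G) \geq -CNw$. For small $\e$ we also have $\nu_G \geq 0$. So \eqref{IE} gives $G_- \leq CNwd/|v|$. Since $G_-$ vanishes for $|v| \leq \e^{-1/2}$, we get $N \leq C d \sqrt\e\,N$. Thus $N = 0$ if $\e$ is small.

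Under the assumptions of Corollary \ref{cor:reg}, the solution $G$ can be taken in $L^2(\R^3; H^s(\O))$. By Theorem \ref{main}, it is the only weak solution.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:reference} (2)]
Here the constants depend only on $A_0$ and $B$. Let $W_0 := e^{-|v|^2/A_0}$ and $W := \la{v} |v|^{-1} W_0$. Since $\max\{|v'|, |v_*'|\} \geq |v - v_*|/2$, the estimate \eqref{cap2} with $a = 1$ gives
\[
Q^+(W, W) \leq C W_0 \int |v - v_*|^\gamma \big( 1 + |v - v_*|^{-2} \big) W_{0*}\,dv_* \leq C \la{v}^\gamma W_0.
\]
Also $\nu_W \leq C\la{v}^\gamma$. We consider the set
\[
\mathcal S := \Big\{ G \ \Big|\ 0 \leq G \leq 2A_0 W,\ \ G \geq (2A_0)^{-1} e^{-A_0 |v|^2} \mbox{ for } |v| \geq 1 \Big\},
\]
which is complete for the norm $\| G \| := \| G/W \|_{L^\infty}$. For $G \in \mathcal S$ we have $c\la{v}^\gamma \leq \nu_G \leq C\la{v}^\gamma$. Hence
\begin{equation} \label{two_sided}
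A_0^{-1} e^{-A_0 |v|^2 - Cd\la{v}/|v|} \leq \mathcal T G \leq A_0 W_0 + C W_0 \min \left\{ 1, \frac{d\la{v}}{|v|} \right\},
\end{equation}
so that $\mathcal T$ maps $\mathcal S$ into itself for small $d$. For $G_1, G_2 \in \mathcal S$, the factors $e^{-\Lambda(t)}$ differ by at most $C t \la{v}^\gamma e^{-ct\la{v}^\gamma} \| G_1 - G_2 \|$. Therefore
\[
|\mathcal T G_1 - \mathcal T G_2| \leq C \tau \la{v}^\gamma W_0 \| G_1 - G_2 \| \leq C d\,W \| G_1 - G_2 \|,
\]
and $\mathcal T$ has a fixed point $G$ for small $d$. By \eqref{two_sided}, $G \leq A_1 W_0$ for some $A_1 = A_1(A_0, B) \geq A_0$. We put $A := 2A_1$ and $\mu := A W_0$, so that $\mu/2 \leq \mu - G \leq \mu$. Given $r$, the lower bound in \eqref{two_sided} shows that $G \geq \underline{G}$ for $|v| \geq r$ if $d$ is small enough.
\end{proof}

\appendix

\section{The entropy inequality}

We first explain why \eqref{entropy} holds for the solutions given by the DiPerna--Lions scheme. For smooth domains the scheme is carried out in \cite{Cer, Ham, JZ}. It yields a renormalized solution $F$ as the limit of solutions $F_j$ to equations with truncated and normalized collision operators, whose data approximate $\Fin$ and $F_0$ in mass, energy and entropy. Since $Q^+(F, F)/(1 + F)$ and $\nu_F$ are integrable on $(0, T) \times \O \times \{|v| \leq R\}$, the function $F$ is a mild solution.

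For $\cM$ as in \eqref{cM}, $\log \cM$ is a collision invariant at each $x$, and $v \cdot \nabla_x \log \cM = \lambda |v|^2$. So $F_j$ satisfies \eqref{entropy} with its own entropy production $D_j$. The functions $F_j(t)$ and their traces on $\Gamma^+$ converge weakly in $L^1$ to $F(t)$ and its trace, and $\iint D(F) \leq \liminf_j \iint D_j(F_j)$ by \cite{DL91}. The remaining terms on the left of \eqref{entropy} which contain $F_j$ are nonnegative convex integrals, because $\lambda \geq 0$. Hence \eqref{entropy} passes to the limit, and no defect measure is needed.

For the stationary problem, the inequality follows from the equation as soon as the collision term is suitably integrable.

\begin{proposition} \label{prop:automatic}
Let $F_0$ be bounded by a Gaussian, and let $F \geq 0$ be a mild solution of \eqref{BVP} such that
\[
\int_\O \int_{\R^3} F (1 + \nu_F) \big( \la{v}^2 + \log(1 + F) \big)\,dvdx < \infty.
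\]
Then $F$ is a weak solution.
\end{proposition}

\begin{proof}
Let $L := \la{v}^2 + \log(1 + F)$ and $P := FF_*$. By Young's inequality,
\[
P' \log(1 + F) \leq H(P'\,|\,MM_*) + MM_* F \leq C P'(L' + L_*') + MM_*(1 + F).
\]
Hence $(P + P')L$ is integrable with respect to $d\Xi\,dx$. For $0 < \sigma < 1$ let $F_\sigma := F + \sigma M$ and $P_\sigma := F_\sigma F_{\sigma *}$. Since $|\log(F_\sigma/\cM)| \leq C_\sigma L$, we may integrate the identity
\[
v \cdot \nabla_x H(F_\sigma\,|\,\cM) = Q(F, F) \log \frac{F_\sigma}{\cM} - \lambda |v|^2 (F_\sigma - \cM)
\]
over $\O \times \R^3$ and symmetrize. The collision term becomes
\[
-\frac12 \int_\O \int_{P > P'} (P - P') \log \frac{P_\sigma}{P_\sigma'}\,d\Xi dx.
\]
By Proposition \ref{prop:log} and \eqref{Theta}, the integrand is at least $-C(P_\sigma' - P')$, which tends to zero in $L^1(d\Xi\,dx)$ as $\sigma \to 0$. We apply Fatou's lemma to this term and on $\Gamma^+$, and dominated convergence to the other terms. The result is $\cR_\cM(F) \leq 0$.
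\end{proof}

\end{document}
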